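# 3d mirror symmetry of vertex functions for ADE quiver gauge theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We define the K-theoretic vertex function of a conical symplectic resolution with isolated fixed points by three axioms that involve only the geometry of the resolution. The axioms have at most one solution up to a scalar, and Okounkov's quasimap count solves them when the resolution is presented as a symplectic GIT quotient. We prove that the resolved Coulomb branch of an ADE quiver gauge theory with minuscule framing has a vertex function, and that it equals the quasimap vertex function of the Nakajima quiver variety after Kähler and equivariant parameters are exchanged. This gives 3d mirror symmetry of vertex functions in types D and E, where the Coulomb side had no definition.

## 1. Introduction

### 1.1. Mirror symmetry of vertex functions

The vertex function of a Nakajima quiver variety $\mathcal M$ counts quasimaps from $\mathbb P^1$ to $\mathcal M$ in equivariant K-theory [Ok]. It is a series in Kähler parameters $z$, with coefficients rational in the framing parameters $a$ and in two further variables $q,\hbar$. According to Aganagic and Okounkov [AO], it should agree with the vertex function of the 3d mirror $\mathcal M^!$ once $z$ and $a$ are exchanged and $\hbar$ is replaced by
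$$\kappa:=q/\hbar .$$
This has been proved for cotangent bundles of full flag varieties [Di], for hypertoric varieties [SZ], and for type A bow varieties [BD].

Quasimap theory needs a GIT presentation, and a Coulomb branch does not come with one. As Dinkins, Krylov and Lance point out [DKL], outside type A no definition of the vertex function of $\mathcal M^!$ has been proposed. Work in types D and E has therefore concerned degenerations:

- The limit $a\to0$ is predicted to factor over the tangent weights of $\mathcal M^!$ [DS, DKL]. Dinkins and Jang proved this in type D with minuscule framing [DJ], and [DKL] reports an ADE proof in preparation by Nakajima, Okounkov and Zhou.
- The specialization $q=\hbar$ is the subject of the quantum Hikita theorem of [DKK].
- In cohomology, Danilenko computed the quantum connection of $\mathcal M^!$ [Da].

We treat the statement with no parameter specialized.

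### 1.2. Vertex functions without quasimaps

Let $X$ be a conical symplectic resolution on which a Hamiltonian torus $\mathsf A$ acts with finitely many fixed points. Definition 2.1 calls a collection of series $(V_p)_{p\in X^{\mathsf A}}$ a *vertex function* if it has poles of a prescribed shape, is bounded at infinity in $\mathsf A$, and satisfies a support condition. The last says that shifting the equivariant parameters by $q^\sigma$, and multiplying by an explicit factor, produces a K-theory class supported on the attracting set of the cocharacter $\sigma$.

**Theorem 1.1** (Theorems 2.3 and 2.4). *A vertex function of $X$ is unique up to multiplication by a series that does not depend on $p$ or on $\mathsf A$. If $X$ is a symplectic GIT quotient as in §2.4, then its quasimap count is a vertex function.*

In particular, up to this scalar, the quasimap count does not depend on the presentation of $X$.

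### 1.3. Mirror symmetry in types ADE

Let $Q$ be an ADE quiver. Take a framing $\lambda=\lambda_1+\dots+\lambda_N$ with each $\lambda_r$ minuscule, and a dimension vector for which $\mu=\lambda-\sum\mathsf v_i\alpha_i$ is dominant. The resolved Coulomb branch $\mathcal M^!$ is a smooth convolution variety over a slice in the affine Grassmannian. The fixed points of both $\mathcal M$ and $\mathcal M^!$ are indexed by *paths*
$$p=(\nu_1,\dots,\nu_N),\qquad \nu_r\in W\lambda_r,\qquad \textstyle\sum_r\nu_r=\mu .$$
Put $u_r=a_{r+1}/a_r$ and $\Phi(x)=\prod_{i\ge0}(1-xq^i)$, and define
$$\Gamma_p=\prod_{\substack{w\in T_p\mathcal M\\ w\to0\text{ as }u\to0}}\frac{\Phi(qw)}{\Phi(\hbar w)},\qquad \Gamma^!_p=\prod_{\substack{w\in T_p\mathcal M^!\\ w\to0\text{ as }z\to0}}\frac{\Phi(qw)}{\Phi(\kappa w)} .$$
Let $V_p$ be the quasimap vertex function of $\mathcal M$, normalized as in §3.2.

**Theorem 1.2** (proved in §6). *The variety $\mathcal M^!$ has a vertex function $V^!$, with Kähler parameters $u$, equivariant parameters $z$, and $\hbar^!=\kappa$, such that for every path $p$*
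$$\Gamma_p\,V_p=\Gamma^!_p\,V^!_p$$
*as power series in $z$ and $u$.*

The theorem identifies the Kähler difference equations of each side with the equivariant difference equations of the other (Corollary 7.2). Quiver varieties with nondominant $\mu$ reduce to the dominant case by Proposition 6.1.

When $\mathcal M^!$ has a presentation as in §2.4, Theorem 1.2 becomes an identity between two quasimap counts. Example 7.3 does this for a family in type D. We do not construct a moduli space with a virtual class for the other Coulomb branches; for them, $V^!$ is specified by the axioms. We also do not derive the analytic form of the identity, which involves elliptic stable envelopes [AO, BD].

### 1.4. Branching and localization

The support condition can be tested on the fixed loci of the root subtori. In $\mathcal M^!$ these loci are slices for $SL_2$. On the Higgs side we freeze the quasimap degrees away from one vertex of $Q$ and regard the adjacent gauge spaces as framings. This is the idea of the branching rule for slant sums in [DKL], although our fixed points need not be slant sums.

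The resulting rank one sum has many more framings than the $SL_2$ slice has steps. The extra framings come in pairs, and a Macdonald difference equation removes the pairs without creating poles in $z$. This is the main step.

The rank one mirror identity is known in other forms [NS, Di, BD], and we reprove it to fix normalizations. Our axioms are modeled on Givental's characterization of $J$-functions [Gi] and on the support and degree axioms for stable envelopes [Ok]. Chalykh's conditions on Baker–Akhiezer functions [Ch] are a similar idea.

### 1.5. Outline

Section 2 gives the axioms and proves Theorem 1.1. Section 3 describes the two branches. Section 4 treats rank one, and Section 5 proves the branching rule. Section 6 proves Theorem 1.2, and Section 7 contains consequences and an example.

## 2. Vertex functions of symplectic resolutions

### 2.1. Notation

Let $\mathbb K$ be an algebraic closure of $\mathbb Q(q,\hbar)$, with compatible roots of $\hbar$ and $\kappa$ fixed. For $n\in\mathbb Z$ put $(x)_n=\Phi(x)/\Phi(q^nx)$, and set
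$$\{w\}_n=\kappa^{n/2}\frac{(\hbar w)_n}{(qw)_n},\qquad \Gamma(w)=\frac{\Phi(qw)}{\Phi(\hbar w)} .$$
Then
$$\{w\}_{m+n}=\{w\}_m\{q^mw\}_n,\qquad \{w\}_n=\{1/\hbar w\}_{-n}=\kappa^{n/2}\,\frac{\Gamma(q^nw)}{\Gamma(w)}. \tag{2.1}$$
The function $\{w\}_n$ tends to $\kappa^{n/2}$ as $w\to0$, and to $\kappa^{-n/2}$ as $w\to\infty$. It has no pole when $w$ is a power of $\hbar$. Among such $w$, it vanishes only at $w=1$ for $n<0$, and at $w=\hbar^{-1}$ for $n>0$; these zeros are simple. A superscript $!$ on $\{w\}_n$ or $\Gamma$ means that $\hbar$ and $\kappa$ are exchanged.

Let $X$ be a smooth connected symplectic variety, projective over $X_0=\operatorname{Spec}\mathbb C[X]$. Suppose a torus $\mathsf T=\mathsf A\times\mathbb C^\times$ acts on it, with $\mathsf A$ preserving the form, so that tangent weights at fixed points come in *dual pairs* $w,\,1/\hbar w$. We assume that:

- some cocharacter of $\mathsf T$ contracts $X_0$ to a point;
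- $X^{\mathsf A}$ is finite;
- each tangent weight at a fixed point restricts to a primitive character of $\mathsf A$.

Fix a lattice $\Lambda$ of line bundles, equivariant for a finite cover of $\mathsf T$, and an ample $\theta\in\Lambda$. We use series $\sum_{d\in\Lambda^*}c_dz^d$ with finitely many terms below each bound on $\langle\theta,d\rangle$.

For a cocharacter $\sigma$ of $\mathsf A$, let $\delta_p(\sigma)$ be the functional $\mathscr L\mapsto\langle\mathscr L|_p,\sigma\rangle$ on $\Lambda$. Let $\operatorname{Attr}_\sigma X$ be the closed set of points $x$ for which $\lim_{c\to0}\sigma(c)x$ exists.

A *wall* is a divisor $\mathsf D=\{\hbar^ma^\alpha=1\}$ in $\mathsf A_{\mathbb K}$, where $\alpha$ is primitive and $m\in\mathbb Q$. Its equation does not involve $q$. Let $\mathcal O_{\mathsf D}$ be the local ring at its generic point. For a closed invariant $Y\subset X$, let
$$K(Y)_{\mathsf D}\subset\bigoplus_{p\in X^{\mathsf A}}\mathcal O_{\mathsf D}$$
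be the $\mathcal O_{\mathsf D}$-span of the fixed point restrictions of equivariant coherent sheaves on $X$ supported on $Y$.

### 2.2. The axioms

Given series $V_p(z,a)$ indexed by $X^{\mathsf A}$, define their *twists* by
$$V^\sigma_p=z^{\delta_p(\sigma)}\,\Theta^\sigma_p\,V_p(z,q^\sigma a),\qquad \Theta^\sigma_p=\prod_{\substack{w\in T_pX\\ \langle w,\sigma\rangle>0}}\{w\}_{\langle w,\sigma\rangle}. \tag{2.2}$$
By (2.1), $\Theta^\sigma_p$ is also the product over any choice of one weight from each dual pair.

**Definition 2.1.** A *vertex function* of $X$ is a collection of series $V_p=1+\sum_{\langle\theta,d\rangle>0}V_{p,d}\,z^d$, with $V_{p,d}\in\mathbb K(\mathsf A)$, satisfying:

- **(V1)** Each $V_{p,d}$ has poles only on divisors $q^n\hbar^ma^\alpha=1$ with $n\in\mathbb Z$ and $\alpha$ primitive.
- **(V2)** Each $V_{p,d}$ has a finite limit along every cocharacter of $\mathsf A$.
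- **(V3)** For every cocharacter $\sigma$ and every wall $\mathsf D$, the coefficient of each power of $z$ in $(V^\sigma_p)_p$ lies in $K(\operatorname{Attr}_\sigma X)_{\mathsf D}$.

**Lemma 2.2.** *Let $\mathsf D=\{\hbar^ma^\alpha=1\}$. A vector $(g_p)$ lies in $K(\operatorname{Attr}_\sigma X)_{\mathsf D}$ if $(g_p)_{p\in Z}\in K(\operatorname{Attr}_\sigma Z)_{\mathsf D}$ for every component $Z$ of $X^{\ker\alpha}$.*

*Proof.* Pushforward from $Z$ multiplies restrictions by the Euler class of the normal bundle. The restrictions of this class are units of $\mathcal O_{\mathsf D}$. By the Cayley–Hamilton theorem its inverse is a polynomial in it, so it acts invertibly on $K(\operatorname{Attr}_\sigma Z)_{\mathsf D}$. ∎

### 2.3. Uniqueness

**Theorem 2.3.** *If $V$ and $V'$ are vertex functions of $X$, then $V_p=c(z)V'_p$ for all $p$, where $c(z)$ is a series with coefficients in $\mathbb K$.*

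*Proof.* Let $\Delta=V-cV'$ for some such series $c$, and let $\Delta_d=(\Delta_{p,d})_p$ be a nonzero coefficient with $\langle\theta,d\rangle$ minimal. We show that $\Delta_{p,d}$ is an element of $\mathbb K$ independent of $p$. We can then correct $c$ and continue by induction.

By (V3) with $\sigma=0$, $\Delta_{p,d}$ has no pole on a wall. Now let $\sigma$ be generic. Then $\operatorname{Attr}_\sigma X$ is paved by the attracting cells $C_{p'}$, and its K-theory is generated by the structure sheaves of their closures. The sheaf for $C_{p'}$ restricts at $p'$ to
$$e_{p'}=\prod_{\substack{w\in T_{p'}X\\ \langle w,\sigma\rangle>0}}(1-\hbar w).$$
Its restriction to another fixed point $p''$ vanishes unless $\langle\theta|_{p''},\sigma\rangle<\langle\theta|_{p'},\sigma\rangle$.

Fix $p$, and let $g$ be the coefficient of $z^{d+\delta_p(\sigma)}$ in $\Delta^\sigma$. By minimality, $g_{p'}=0$ whenever $\langle\theta|_{p'},\sigma\rangle>\langle\theta|_p,\sigma\rangle$. Triangularity and (V3) give
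$$\Theta^\sigma_p\,\Delta_{p,d}(q^\sigma a)=g_p\in e_p\,\mathcal O_{\mathsf D}$$
for every wall $\mathsf D$. Every nonconstant factor of $\Theta^\sigma_p/e_p$ involves $q$, so this ratio is a unit of $\mathcal O_{\mathsf D}$. Hence $\Delta_{p,d}(q^\sigma a)$ has no pole on any wall.

Suppose $\Delta_{p,d}$ had a pole on $q^n\hbar^ma^\alpha=1$ with $n\ne0$. As $\alpha$ is primitive, there is a generic $\sigma$ with $\langle\alpha,\sigma\rangle=-n$. The shift by $q^\sigma$ moves the pole to a wall, which is impossible. So $\Delta_{p,d}$ is a Laurent polynomial by (V1), and a constant by (V2).

The central fiber of $X\to X_0$ is connected and projective, so any two fixed points are joined by a chain of invariant curves. Each curve is fixed pointwise by the kernel of a tangent weight $w$. By (V3) with $\sigma=0$, the constants at its two ends agree on the wall $w=1$. They are therefore equal. ∎

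### 2.4. Quasimap counts

Let $\tilde{\mathsf G}$ be an extension of $\mathsf A$ by a reductive group $\mathsf G$, and let $\mathbf N$ be a representation of $\tilde{\mathsf G}\times\mathbb C^\times$. Suppose that
$$X=(\mathbf N\oplus\hbar^{-1}\mathbf N^*)/\!\!/\!\!/_\theta\,\mathsf G,$$
that $\mathsf G$ acts freely on the semistable part of the zero level of the moment map, and that $\Lambda$ is the character lattice of $\mathsf G$. Assume also that at each fixed point the nonzero $\mathsf A$-weights of $\mathbf N$ and of $\operatorname{Lie}\mathsf G$ are primitive. For a quiver variety with its framing torus, these weights are the $a_r/a_{r'}$.

We use quasimaps as in [CKM, Ok], with polarization $T^{1/2}=\mathbf N-\operatorname{Lie}\mathsf G$. We rescale the Kähler parameters by $(-q^{1/2})^{\deg T^{1/2}}$. If $T^{1/2}$ splits along a fixed quasimap as $\sum_w w\,\mathcal O(d_w)$, the localization contribution is then
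$$\prod_{w\in T^{1/2}}\{w\}_{d_w}. \tag{2.3}$$
On a fixed component of positive dimension, the moving part is given by the same expression in Chern roots.

**Theorem 2.4.** *The quasimap count of $X$ is a vertex function. Moreover, each coefficient of $V^\sigma$ comes from $K_{\mathsf T}(\operatorname{Attr}_\sigma X)$ after inverting only elements $1-q^nw$ with $n\ne0$.*

*Proof.* Properties (V1) and (V2) follow from (2.3), because the fixed components are proper.

Consider $\sigma$-twisted quasimaps that are nonsingular at $\infty$. The twist turns a direction of weight $w$ into a line bundle of degree $\langle w,\sigma\rangle$. We let the torus $\mathbb C^\times_q$ rotating $\mathbb P^1$ act trivially on the fiber over $\infty$. In each degree, evaluation at $\infty$ is proper on the $\mathbb C^\times_q$-fixed locus [Ok, §§7–8].

A coordinate on $X_0$ along a repelling direction pulls back to a section of a line bundle of negative degree, so it vanishes. Thus evaluation takes values in $\operatorname{Attr}_\sigma X$. The pushforward of the localized virtual class is supported there. Its denominators come from the virtual normal bundle, all of whose weights involve $q$.

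Fixed twisted quasimaps based at $p$ correspond bijectively to untwisted ones ([Ok, §8.2], [DKL, §3.4]). The bijection shifts the degree by $\delta_p(\sigma)$ and replaces $d_w$ by $d_w+\langle w,\sigma\rangle$. By (2.1) and (2.3), the pushforward restricts at $p$ to $V^\sigma_p$. ∎

## 3. Higgs and Coulomb branches

We identify weights and coweights of $\mathfrak g_Q$ using the form $(\,,)$. For a path, write $\mu_{<r}=\nu_1+\dots+\nu_{r-1}$, and define $\mu_{\le r}$ and $\mu_{>r}$ similarly. We allow nondominant $\mu$ except when speaking of $\mathcal M^!$. The Weyl group acts on paths termwise.

### 3.1. Heaps

Let $\omega_j$ be minuscule and $\nu\in W\omega_j$, and let $w_\nu$ be the shortest element taking $\omega_j$ to $\nu$. The heap $H_\nu$ of $w_\nu$ is a poset whose elements, called *boxes*, have colors $c(x)\in Q_0$. We adjoin a least element $\hat0$ for the framing, and give it a new color adjacent only to $j$. We use these standard facts [Pr, St, DEKM]:

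- Elements of equal or adjacent colors are comparable.
- There is a rank function $h$ with $h(\hat0)=0$. An element $x$ covers $x'$ exactly when their colors are adjacent and $h(x)=h(x')+1$.
- If $(\nu,\alpha_i)=1$, then $H_{s_i\nu}$ is obtained from $H_\nu$ by adding a maximal box of color $i$ and height $(w_\nu\rho,\alpha_i)$.

Induction on the last fact gives
$$\omega_j-\nu=\sum_x\alpha_{c(x)},\qquad \sum_{\beta>0,\ (\beta,\nu)=-1}\beta=\rho-w_\nu\rho=\sum_xh(x)\,\alpha_{c(x)}. \tag{3.1}$$

Call an element a *neighbor of $i$* if its color is adjacent to $i$.

**Lemma 3.1.** *If $(\nu,\alpha_i)=0$, the neighbors of $i$ can be divided into pairs indexed by the boxes $x$ of color $i$. Each pair consists of a lower partner covered by $x$ and an upper partner covering $x$. If $(\nu,\alpha_i)=-1$, the same holds, except that the top box of color $i$ has only a lower partner. We call that neighbor single.*

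When $(\nu,\alpha_i)=1$, we use the partners and the single neighbor of $H_{s_i\nu}$.

*Proof.* The number $(\nu,\alpha_i)$ equals the number of neighbors minus twice the number of boxes of color $i$. It is $1$ just before such a box is added and $-1$ just after. So there is one neighbor below the first box, there are two between consecutive boxes, and there are $1+(\nu,\alpha_i)$ above the last.

Every box covers a neighbor, and every nonmaximal box is covered by one. If one neighbor plays both roles for two consecutive boxes, the other neighbor between them has the same height and can take either role. ∎

### 3.2. The Higgs branch

Take the stability condition $(1,\dots,1)$, and give every arrow of the doubled framed quiver weight $\hbar^{-1/2}$. The fixed point $p$ is the direct sum of the modules attached to the heaps $H_{\nu_r}$ in [DEKM]. These modules have bases indexed by boxes, with nonzero matrix entries exactly along covering relations. An element $x$ of the $r$-th heap, including $\hat 0$, has weight
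$$\mathsf a_x=a_r\hbar^{h(x)/2}.$$

The weights in each tautological bundle are distinct. A fixed quasimap is therefore a choice of degrees $d_x$ for which every nonzero matrix entry extends to a section. Equivalently, $d$ is a *reverse plane partition*: an order-preserving function on the heaps with $d_{\hat0}=0$. Formula (2.3) becomes (compare [DJ, DKK])
$$V_p=\sum_d\ \prod_xz_{c(x)}^{d_x}\prod_{\{x,x'\}}\Big\{\hbar^{-1/2}\frac{\mathsf a_x}{\mathsf a_{x'}}\Big\}_{d_x-d_{x'}}\prod_{(x,x')}\Big\{\frac{\mathsf a_x}{\mathsf a_{x'}}\Big\}_{d_x-d_{x'}}^{-1}. \tag{3.2}$$
The second product runs over unordered pairs of elements with adjacent colors, and is well defined by (2.1). The third runs over ordered pairs of distinct boxes of the same color. Both include pairs from different heaps. We expand all coefficients in $u$, so that $V_p\in\mathbb K[[z,u]]$.

### 3.3. The Coulomb branch

Let $G$ be the adjoint group of $\mathfrak g_Q$, let $\mathsf A$ be its maximal torus, and let $\tau$ be the loop variable. The convolution variety
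$$\widetilde{\mathrm{Gr}}=\mathrm{Gr}^{\lambda_1}\tilde\times\cdots\tilde\times\mathrm{Gr}^{\lambda_N}$$
parametrizes chains $(L_1,\dots,L_N)$ in the affine Grassmannian. For dominant $\mu$, the resolved Coulomb branch $\mathcal M^!$ is the subvariety on which $L_N$ lies in the transversal slice $\mathcal W_\mu=G_1[\tau^{-1}]\tau^\mu$ ([BFN1, BFN2]; see [DKL, §7.1]). The path $p$ labels the point with $L_r=\tau^{\mu_{\le r}}$.

We give $\tau^n\mathfrak g_\beta$ the weight $e^\beta\kappa^n$, and use the coordinates $z^\beta=e^\beta\kappa^{(\beta,\mu)/2}$, with $z_i=z^{\alpha_i}$. Put
$$\xi_{r,\beta}=\kappa^{-1/2}\,z^\beta\,\kappa^{(\beta,\,\mu_{<r}-\mu_{>r})/2}.$$

The $r$-th step of $\widetilde{\mathrm{Gr}}$ contributes the tangent weights $e^\beta\kappa^{(\beta,\mu_{<r})}$ for all roots $\beta$ with $(\beta,\nu_r)=1$. Subtracting the tangent space to $\mathrm{Gr}^\mu$ leaves
$$T_p\mathcal M^!=\sum_r\ \sum_{\beta>0,\ (\beta,\nu_r)=-1}\Big(\xi_{r,\beta}+\frac1{\kappa\,\xi_{r,\beta}}\Big). \tag{3.3}$$
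Thus $\Gamma^!_p=\prod\Gamma^!(\xi_{r,\beta})$, over the same pairs $(r,\beta)$. We use this formula to define $\Gamma^!_p$ for all $\mu$.

The lattice $\Lambda$ is generated by the determinant bundles $\mathscr D_r$ of $L_r$ for $r<N$, and $u_r$ is the Kähler parameter of $\mathscr D_r$. We have $\mathscr D_r|_p=e^{\mu_{\le r}}\kappa^{(\mu_{\le r},\mu_{\le r})/2}$. Up to a factor independent of $p$, this gives
$$u^{\delta_p(\sigma)}=\prod_ra_r^{-(\nu_r,\sigma)}. \tag{3.4}$$

For $2v\le M$, let $Z_{M,v}$ be the corresponding variety for $GL_2$. It parametrizes chains of lattices $\mathbb C[[\tau]]^2=L_0\supset\dots\supset L_M$ with one-dimensional quotients and $L_M\in\mathcal W_{(M-v,v)}$. Its fixed points are the subsets $S\subset\{1,\dots,M\}$ of size $v$, which record the steps in the second coordinate.

Let $\alpha$ be a root with $(\alpha,\mu)\ge0$. The $\ker\alpha$-fixed locus of the affine Grassmannian is the affine Grassmannian of a Levi subgroup of semisimple rank one. Hence the component of $\widetilde{\mathrm{Gr}}{}^{\ker\alpha}$ through $p$ is a rank one convolution variety, and it contains a copy of $Z_{M,v}$. Its $M$ steps are the $r$ with $(\alpha,\nu_r)\ne0$, and $p$ corresponds to $S=\{r:(\alpha,\nu_r)=-1\}$. For $\mu$ dominant and $\alpha>0$, these copies are the components of $(\mathcal M^!)^{\ker\alpha}$.

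## 4. Rank one

In this section $z$ is a single variable.

### 4.1. A difference equation

Let $b_1,\dots,b_M$ be variables, let $S\subset\{1,\dots,M\}$ have size $v$, and let $m\in\mathbb Z^M$. Writing $|\cdot|$ for the sum of entries, define
$$F^m_S=z^{-|m|/2}\sum_{d\in\mathbb Z^S}z^{|d|}\prod_{s\in S}\prod_{l=1}^M\{b_s/b_l\}_{d_s-m_l}\prod_{\substack{s,s'\in S\\ s\ne s'}}\{b_s/b_{s'}\}^{-1}_{d_s-d_{s'}} . \tag{4.1}$$
Only terms with $d_s\ge m_s$ contribute. This is a twisted vertex function of $T^*\mathrm{Gr}(v,M)$. Set
$$g(t)=\frac{\kappa^{1/2}t-\kappa^{-1/2}}{t-1},\qquad [n]=\frac{\kappa^{n/2}-\kappa^{-n/2}}{\kappa^{1/2}-\kappa^{-1/2}},\qquad \beta_l=q^{m_l}b_l,$$
and let $\mathbf 1_l$ denote the $l$-th basis vector.

**Lemma 4.1.** *We have*
$$\sum_l\prod_{k\ne l}g(\beta_l/\beta_k)\,F_S^{m+\mathbf 1_l}=\big(z^{-1/2}[M-v]+z^{1/2}[v]\big)F^m_S .$$

*Proof.* Let $\mathsf f(d,m)$ be the product of braces in (4.1), and put $x_s=q^{d_s}b_s$. We use the identities
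$$\{w\}_{n-1}/\{w\}_n=g(q^{-n}w^{-1})^{-1},\qquad g(t/\kappa)=g(1/t)^{-1}.$$
The first gives $\mathsf f(d,m+\mathbf 1_l)=\mathsf f(d,m)\prod_sg(\beta_l/x_s)^{-1}$. The residue theorem for $\prod_lg(t/\beta_l)\prod_sg(t/x_s)^{-1}\,dt/t$ gives
$$\sum_l\prod_{k\ne l}g(\beta_l/\beta_k)\prod_sg(\beta_l/x_s)^{-1}=[M-v]+\sum_sB_s,$$
where
$$B_s=\prod_lg(\beta_l/x_s)^{-1}\prod_{s'\ne s}g(x_{s'}/x_s).$$
Now $B_s=0$ when $d_s=m_s$, and in general
$$B_s\,\mathsf f(d,m)=\mathsf f(d-\mathbf 1_s,m)\prod_{s'\ne s}g(q^{-1}x_s/x_{s'}).$$
Shift $d_s$ by one in the $s$-th sum, and use $\sum_s\prod_{s'\ne s}g(x_s/x_{s'})=[v]$. The terms $B_s$ then contribute $z[v]$, and the lemma follows. ∎

### 4.2. The mirror in rank one

Let $\phi(b;y)$ be the quasimap vertex function of $Y=T^*\mathrm{Fl}_M$, with $\kappa$ in place of $\hbar$ and with Kähler parameters $b_{l+1}/b_l$. We take it at the flag $\mathbb C^M=L_0\supset\dots\supset L_M=0$ for which $L_{l-1}/L_l$ has weight $y_l$. This series is the Macdonald function of [NS] and [BFS, §§1.3, 3]. In our normalization it satisfies
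$$\sum_l\kappa^{\,l-(M+1)/2}\,y_l^{-1}\prod_{k\ne l}g(b_l/b_k)\ \phi(\dots,qb_l,\dots;y)=\Big(\sum_ly_l^{-1}\Big)\phi(b;y). \tag{4.2}$$

Given $S$, let $j_l$ be the number of $k<l$ that lie in the same one of $S,S^c$ as $l$. Specialize
$$y_l=z^{1/2}\kappa^{\,j_l-(M-v-1)/2}\quad(l\notin S),\qquad y_l=z^{-1/2}\kappa^{\,j_l-(v-1)/2}\quad(l\in S). \tag{4.3}$$
Up to a common factor, these are the weights of the line bundles $L_{l-1}/L_l$ on $Z_{M,v}$. Define
$$\psi^m_S=\prod_l\big(\kappa^{\,l-(M+1)/2}y_l^{-1}\big)^{m_l}\,\phi(q^mb;y).$$
Let $\Gamma_S$ and $\Gamma^!_S$ be the factors of §1.3 for the quiver $A_1$, with framing parameters $b$.

**Proposition 4.2.** *We have $\Gamma_SF^m_S=\Gamma^!_S\,\psi^m_S$. Moreover $\psi^m_{S^c}(z^{-1})=\psi^m_S(z)$.*

*Proof.* Replacing $d_s$ by $d_s+m_s$ in (4.1) gives
$$F^m_S=z^{\sum_{s\in S}m_s-|m|/2}\prod_{s\in S,\ l\notin S}\{b_s/b_l\}_{m_s-m_l}\ F^0_S(q^mb).$$
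The factor $\Gamma_S$ contains $\Gamma(b_s/b_l)$ for $s>l$ and $\Gamma(b_l/\hbar b_s)$ for $s<l$. By (2.1),
$$\Gamma_SF^m_S=\prod_l\big(\kappa^{\,l-(M+1)/2}y_l^{-1}\big)^{m_l}\,(\Gamma_SF^0_S)(q^mb).$$
Since $\sum_ly_l^{-1}=z^{-1/2}[M-v]+z^{1/2}[v]$, Lemma 4.1 says that $\Gamma_SF^0_S$ solves (4.2).

A power series solution of (4.2) is determined by its constant term. Indeed, the recursion for the coefficient of $b^e$ divides by $\sum_ly_l^{-1}(q^{e_l}-1)$, which is nonzero for $e\ne0$. Using the limits of the braces and the $q$-binomial theorem, the constant term of $\Gamma_SF^0_S$ is
$$\prod_{s\in S}\sum_{d\ge0}\{1\}_d\,(\kappa^{1/2}\xi_s)^d=\prod_{s\in S}\Gamma^!(\xi_s)=\Gamma^!_S .$$
Here $\xi_s=\xi_{s,\alpha}$ for the positive root $\alpha$ of $A_1$. This proves the first claim. The second holds because (4.3) is unchanged by $(z,S)\mapsto(z^{-1},S^c)$. ∎

### 4.3. The support condition in rank one

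**Proposition 4.3.** *Let $2v\le M$. Let $\sigma$ be the cocharacter acting on $z$ with weight $n$, and let $\mathsf D$ be a wall $\{\kappa^kz=1\}$. Then the coefficient of each monomial in $b$ in the vector*
$$\Big(\prod_{s\in S}b_s^{\,n}\cdot\frac{\Gamma^!_S(q^nz)}{\Gamma^!_S(z)}\,\psi^m_S(q^nz)\Big)_{|S|=v}$$
*lies in $K(\operatorname{Attr}_\sigma Z_{M,v})_{\mathsf D}$.*

Here and below we adjoin $z^{1/2}$ when needed.

*Proof.* Up to a scalar, the vector for general $m$ comes from the vector for $m=0$ by substituting $b\mapsto q^mb$ and multiplying by a line bundle. So let $m=0$, and write $Z=Z_{M,v}$.

By Mirković and Vybornov [MV], the action of $\tau$ on $L_0/L_M$ embeds $Z$ equivariantly in $Y$. Its image is the preimage, under the moment map, of an affine subspace of $\mathfrak{gl}_M$ transversal to a nilpotent orbit. The torus acts on $Y$ through the specialization (4.3). So there are a representation $E$ and an equivariant map $\pi:Y\to E$, smooth along $Z$, with $Z=\pi^{-1}(0)$.

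By Theorem 2.4, $\phi^\sigma$ is a class supported on $\operatorname{Attr}_\sigma Y$ whose denominators all involve $q$. It may therefore be restricted to the smaller torus. The map $\pi$ sends $\operatorname{Attr}_\sigma Y$ into the nonrepelling part $E^{\ge0}$. By the excess intersection formula, $\phi^\sigma|_Z$ is the Euler class of $E^{<0}$ times a class supported on $\operatorname{Attr}_\sigma Z$.

On the other hand, $TY|_Z=TZ+E$. So the factor $\Theta^\sigma$ of $Y$ is that of $Z$ times a factor for $E$. As in the proof of Theorem 2.3, the latter is the Euler class of $E^{<0}$ times a unit of $\mathcal O_{\mathsf D}$. Cancel it. Up to a monomial independent of $S$, what remains of (2.2) is the vector in the statement. ∎

## 5. Branching at a vertex

### 5.1. Removing pairs

Fix a vertex $i$ and a path. Let $M$ be the number of $r$ with $(\nu_r,\alpha_i)\ne0$, and number these $r$ by $1,\dots,M$ in order. For $S\subset\{1,\dots,M\}$, let $p_S$ be the path obtained by applying $s_i$ to some of these $\nu_r$, so that $(\nu_r,\alpha_i)=-1$ exactly for $r\in S$. The heaps of the paths $p_S$ differ only in maximal boxes of color $i$, and $s_ip_S=p_{S^c}$.

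By Lemma 3.1, the neighbors of $i$ in all the heaps consist of $M$ singles and some pairs $(l_k,l'_k)$, $1\le k\le K$. None of this depends on $S$. Put $b_l=\hbar^{1/2}\mathsf a_l$ for each neighbor $l$. The boxes of color $i$ in $p_S$ are indexed by their lower partners, which form the set
$$\tilde S=S\cup\{l_1,\dots,l_K\}.$$
The box with lower partner $l$ has weight $b_l$, and $b_{l'_k}=\hbar b_{l_k}$.

Multiply both $b_{l_k}$ and $b_{l'_k}$ by $\epsilon^k$, where $\epsilon$ is a new variable. Let $\tilde F^m_S(\epsilon)$ be the series (4.1), with $z=z_i$, formed from all the neighbors and the subset $\tilde S$. Lemma 4.1 remains valid for these values of $b$. We keep the notation $F^n_S$ for the series formed from the singles alone.

**Lemma 5.1.** *There is a finite expansion*
$$\tilde F^m_S(\epsilon)=\sum_{n\in\mathbb Z^M}c_n(z_i)\,F^n_S,$$
*where each $c_n$ is a Laurent polynomial in $z_i^{1/2}$ over $\mathbb K(\epsilon)[[u]]$. The $c_n$ depend on $S$ only through $|S|$. Replacing $|S|$ by $M-|S|$ replaces $c_n(z_i)$ by $c_n(z_i^{-1})$.*

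*Proof.* We remove one pair $(l,l')$ at a time. The factors $\{1\}_{d_l-m_l}\{\hbar^{-1}\}_{d_l-m_{l'}}$ force $m_l\le d_l\le m_{l'}$. So the series vanishes if $m_{l'}<m_l$.

Suppose $m_{l'}=m_l$. For any other $s\in\tilde S$, put $n=d_s-m_l$. The factors coupling $s$ to the pair are
$$\{b_s/b_l\}_n\,\{b_s/\hbar b_l\}_n\,\{b_s/b_l\}_n^{-1}\,\{b_l/b_s\}_{-n}^{-1}=1,$$
by (2.1). So the series equals $\prod_{k\ne l,l'}\{b_l/b_k\}_{m_l-m_k}$ times the series with the pair deleted. This factor does not depend on $S$ or $z_i$.

Suppose $m_{l'}>m_l$, and apply Lemma 4.1 at $m-\mathbf 1_{l'}$. The coefficient of $\tilde F^m_S$ is invertible in $\mathbb K(\epsilon)[[u]]$. To see this, note that its factor for the index $l$ is $g(\hbar q^j)$ with $j\ge0$, which is nonzero. Each other factor is either a nonzero function of $\epsilon$ or a series in $u$ with nonzero constant term. All other terms of the equation have smaller $m_{l'}-m_l$, so we may use induction.

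The only coefficient in this recursion that involves $S$ or $z_i$ is the eigenvalue in Lemma 4.1. It is a Laurent polynomial in $z_i^{1/2}$ and has the required symmetry. ∎

### 5.2. The branching rule

**Lemma 5.2.** *Let $d'$ be an order-preserving function on the elements not of color $i$, vanishing at each $\hat0$. Let $m$ be its restriction to the neighbors of $i$. Then $\tilde F^m_S(\epsilon)$ is coefficientwise regular at $\epsilon=1$. Moreover, $z_i^{|m|/2}\tilde F^m_S(1)$ is the sum, over reverse plane partitions extending $d'$, of those factors in (3.2) that involve color $i$.*

*Proof.* The terms of $\tilde F^m_S(\epsilon)$ are indexed by the extensions $d$ of $d'$ that satisfy the inequalities between boxes and their partners. By §2.1, each other violated covering inequality contributes a simple zero at $\epsilon=1$.

A pole can come only from the last product in (4.1). It occurs exactly when $x,x'$ are boxes of color $i$ in one heap, with $h(x')=h(x)+2$ and $d_x>d_{x'}$, and it is simple. In that case the upper partner $l'$ of $x$ and the lower partner $l$ of $x'$ both cover $x$ and are both covered by $x'$. We have
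$$m_l\le d_{x'}<d_x\le m_{l'} .$$
So the inequalities $d_x\le m_l$ and $m_{l'}\le d_{x'}$ both fail, which gives two zeros. Different poles use different zeros.

Hence a term tends to $0$ unless $d$ is a reverse plane partition. If it is one, there are no zeros or poles, and we may set $\epsilon=1$. ∎

For every path, define
$$U_p=\Gamma_pV_p/\Gamma^!_p\in\mathbb K[[z,u]].$$
For $j\ne i$, put $t_j=z_jz_i^{1/2}$ if $j$ is adjacent to $i$, and $t_j=z_j$ otherwise. These monomials are $s_i$-invariant. Factor $\Gamma^!_{p_S}=\Gamma^!_S\,\Gamma'_S$, where $\Gamma'_S$ collects the roots other than $\alpha_i$.

**Theorem 5.3.** *Fix $v$. Modulo any given power of the ideal $(t,u)$, there is a finite expansion*
$$U_{p_S}\equiv\frac1{\Gamma'_S}\sum_nC_n(z_i,t,u)\,\psi^n_S(z_i)\qquad\text{for all } S \text{ with }|S|=v, \tag{5.1}$$
*with $C_n\in\mathbb K[z_i^{\pm1/2},t,u]$ independent of $S$. The $C_n$ can be chosen so that (5.1) also holds for $|S|=M-v$ with coefficients $C_n(z_i^{-1},t,u)$.*

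*Proof.* Group the terms of (3.2) according to $d'$. Neither the range of $d'$ nor the factors not involving color $i$ depend on $S$. By Lemma 5.2,
$$V_{p_S}=\sum_{d'}t^{d'}\gamma_{d'}(u)\,\tilde F_S^{m(d')}(1),$$
where $\gamma_{d'}\in\mathbb K[[u]]$ is independent of $S$, and $t^{d'}=\prod_xt_{c(x)}^{d'_x}$.

Fix $d'$, and work modulo a power of $(u)$. Form one vector from the series $\tilde F^m_S(\epsilon)$ for $|S|=v$, followed by those for $|S|=M-v$. By Lemma 5.1, it lies in $\mathbb K(\epsilon)\otimes\mathcal N$ for a finite-dimensional $\mathbb K$-space $\mathcal N$. This space is spanned by vectors whose first block is $(u^ez_i^{j/2}F^n_S)_S$ and whose second block is $(u^ez_i^{-j/2}F^n_S)_S$.

Coordinates in a basis of $\mathcal N$ are linear combinations of finitely many series coefficients. They are therefore regular at $\epsilon=1$, and the value at $\epsilon=1$ lies in $\mathcal N$.

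The part of $T_{p_S}\mathcal M$ involving color $i$ is
$$\sum_{s\in\tilde S,\ l\notin\tilde S}\big(b_s/b_l+b_l/\hbar b_s\big).$$
A single $j$ and a pair $(l_k,l'_k)$ contribute $b_{l_k}/b_j+b_j/\hbar b_{l_k}$, whether or not $j\in S$. So $\Gamma_{p_S}$ is $\Gamma_S$ times a series in $u$ independent of $S$. Proposition 4.2 now gives (5.1). ∎

## 6. Proof of mirror symmetry

We show that, for dominant $\mu$, the series $U_p$ form a vertex function of $\mathcal M^!$. Theorem 1.2 then holds with $V^!=U$. Write $U_p=\sum_eU_{p,e}(z)\,u^e$.

### 6.1. Poles and limits

**Proposition 6.1.** *For every path $p$:*

1. *$U_{p,e}$ is rational, with poles only on divisors $q^n\kappa^mz^\beta=1$ where $\beta$ is a root;*
2. *$U_{wp}(wz)=U_p(z)$ for all $w\in W$;*
3. *$U_{p,e}$ has a finite limit along every cocharacter, and $U_{p,0}=1$.*

*Proof.* Fix $e$. Let $P_e(z)$ be a product of factors $1-q^n\kappa^mz^{\pm1}$ that clears the denominators of the coefficients of $\phi$ up to order $|e|$, for all specializations (4.3) with $M\le N$. We may take $P_0=1$.

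Fix $i$. By Theorem 5.3, $P_e(z_i)U_{p,e}$ is a series in $t$ whose coefficients are Laurent polynomials in $z_i^{1/2}$. The reflection $s_i$ permutes the positive roots other than $\alpha_i$, so it takes $\Gamma'_S$ to $\Gamma'_{S^c}$. Theorem 5.3 and Proposition 4.2 then show that $s_i$ takes $U_{p,e}$ to $U_{s_ip,e}$, coefficientwise in $t$.

Multiply by the $W$-invariant Laurent polynomial $P=\prod_\beta P_e(z^\beta)$, the product being over all roots. The formal sums $G_p=PU_{p,e}$ satisfy $s_iG_p=G_{s_ip}$ monomial by monomial, for every $i$. Hence $wG_p=G_{wp}$ for all $w$.

Each $G_p$ is supported in a translate of the positive root cone. Taking $w$ to be the longest element shows that it is also supported in a translate of the negative cone. So $G_p$ is a Laurent polynomial, which proves (1) and (2).

Since $U_{p,e}$ is also a power series in $z$, it is a polynomial in $z$ divided by factors $1-cz^\beta$ with $\beta>0$. It therefore has a limit along every dominant cocharacter, and by (2) along every cocharacter. Finally, $U_{p,0}$ is a bounded Laurent polynomial with constant term $1$, so it equals $1$. ∎

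This proves (V1), (V2) and the normalization.

### 6.2. The support condition

For any $\mu$, define
$$U^\sigma_p=\prod_ra_r^{-(\nu_r,\sigma)}\cdot\Theta^\sigma_p\cdot U_p(q^\sigma z),\qquad \Theta^\sigma_p=\prod_r\prod_{\beta>0,\ (\beta,\nu_r)=-1}\{\xi_{r,\beta}\}^!_{(\beta,\sigma)} .$$
For dominant $\mu$ this is the twist (2.2), up to a monomial independent of $p$, by (3.3) and (3.4).

Let $\mathscr L^\sigma=\bigotimes_j(\det\mathcal V_j)^{(\alpha_j,\sigma)}$, where the $\mathcal V_j$ are the tautological bundles of $\mathcal M$. Its weight at $p$ is $\prod_x\mathsf a_x^{(\alpha_{c(x)},\sigma)}$, the product being over boxes. By (2.1) and (3.1),
$$U^\sigma_p=\prod_ra_r^{-(\lambda_r,\sigma)}\cdot\mathscr L^\sigma|_p\cdot\frac{\Gamma^!_p(q^\sigma z)}{\Gamma^!_p(z)}\,U_p(q^\sigma z). \tag{6.1}$$

Now let $\mu$ be dominant, and let $\mathsf D$ be a wall in the direction $\alpha$. If $\alpha$ is not a root, then $(\mathcal M^!)^{\ker\alpha}$ is finite and $U^\sigma_p$ is regular along $\mathsf D$, so Lemma 2.2 applies. Otherwise we may take $\alpha>0$. By Lemma 2.2, it is enough to check (V3) on each component $Z=Z_{M,v}$ of the fixed locus.

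**Reduction to a simple root.** Choose $w\in W$ with $w\alpha=\alpha_i$ simple. Replacing $(p,z,\sigma)$ by $(wp,wz,w\sigma)$ does not change $U_p$, by Proposition 6.1. It affects $\Theta^\sigma_p$ only through the positive roots $\beta$ with $w\beta<0$. For each of them, (2.1) shows that the product over steps with $(\beta,\nu_r)=-1$ is replaced by the same product over steps with $(\beta,\nu_r)=1$.

The weight $\xi_{r,\beta}$ depends only on the midpoint of $(\beta,\mu_{<r})$ and $(\beta,\mu_{\le r})$. The upward and downward crossings of each level cancel, except for those between $0$ and $(\beta,\mu)$. So the ratio of the two products does not depend on $p$. It is a unit along $\mathsf D$, because $\beta\ne\pm\alpha$.

We may therefore assume that $\alpha=\alpha_i$, at the cost of knowing only $(\alpha_i,\mu)\ge0$ instead of dominance. The variety $Z$ sits in $\widetilde{\mathrm{Gr}}$ as in §3.3, and its fixed points are the $p_S$ with $|S|=v$.

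**The simple root.** Put $n=(\alpha_i,\sigma)$. Up to a factor independent of $S$, we have $\mathscr L^\sigma|_{p_S}=\prod_{s\in S}b_s^{\,n}$. Substitute (5.1) into (6.1). The factors $\Gamma'_S(q^\sigma z)$ cancel. Up to a monomial independent of $S$, and to any order in $(t,u)$, we obtain
$$U^\sigma_{p_S}\equiv\frac1{\Gamma'_S(z)}\sum_mC_m(q^\sigma z,u)\cdot\prod_{s\in S}b_s^{\,n}\cdot\frac{\Gamma^!_S(q^nz_i)}{\Gamma^!_S(z_i)}\,\psi^m_S(q^nz_i). \tag{6.2}$$
By Proposition 4.3, the sum has coefficients in $K(\operatorname{Attr}_\sigma Z)_{\mathsf D}$.

The factor $\Gamma'_S$ is a characteristic class on $Z$. Indeed, restrict the relative tangent bundles of the steps of $\widetilde{\mathrm{Gr}}$ to $Z$. Take the summands on which $\ker\alpha_i$ acts by restrictions of negative roots other than $-\alpha_i$. Their weights at $p_S$ are the $1/\kappa\xi_{r,\beta}$ with $\beta>0$, $\beta\ne\alpha_i$ and $(\beta,\nu_r)=-1$. So $1/\Gamma'_S$ is a series in $t$ whose coefficients are restrictions of K-theory classes of $Z$. Multiplication by it preserves the support condition.

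Thus each coefficient of $(U^\sigma_{p_S})_S$, as a series in $t$ and $u$, lies in $K(\operatorname{Attr}_\sigma Z)_{\mathsf D}$. At this point we are working over the local ring of $\mathsf D$ in the $z_i$-line. That ring is a discrete valuation ring, so the module is a lattice and has a basis.

By Proposition 6.1, the coordinates in this basis of a coefficient of $u$ are rational functions of $z$. Their denominators are a polynomial in $z_i$ times factors that are invertible in $\mathbb K[z_i^{\pm1/2}][[t]]$. Their $t$-expansions are regular along $\mathsf D$, so they are regular along $\mathsf D$. This proves (V3) and completes the proof of Theorem 1.2. ∎

## 7. Consequences

### 7.1. Limits

**Corollary 7.1.** *For every ADE quiver with minuscule framing, $V_p|_{u=0}=\Gamma^!_p$. For dominant $\mu$, we also have $V^!_p|_{z=0}=\Gamma_p$.*

*Proof.* The first claim is the equality $U_{p,0}=1$. The second is Theorem 1.2 at $z=0$. ∎

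The first identity is the minuscule case of the factorization discussed in §1.1. The second fixes the scalar left free by Theorem 2.3.

### 7.2. Difference equations

Write $\doteq$ for equality up to a monomial independent of $p$. Let $V^{(r)}$ be the twist of $V$ by the cocharacter that scales $a_r$. The bundles $\mathscr D_0$ and $\mathscr D_N$ have constant weights.

**Corollary 7.2.** *Mirror symmetry exchanges shifts of Kähler parameters with twists:*
$$\Gamma_p\,\mathscr L^\sigma|_p\,V_p(q^\sigma z)\doteq\Gamma^!_p\,V^{!,\sigma}_p,\qquad \Gamma_p\,V^{(r)}_p\doteq\Gamma^!_p\,\big(\mathscr D_{r-1}\mathscr D_r^{-1}\big)\big|_p\,V^!_p\big|_{a_r\mapsto qa_r}.$$

*Proof.* The first identity is (6.1). For the second, note that $T_p\mathcal M$ has $(\lambda_r,\lambda_{r'})-(\nu_r,\nu_{r'})$ weights proportional to $a_{r'}/a_r$, for each $r'\ne r$. By (2.1) and (2.2),
$$\Gamma_pV^{(r)}_p\doteq z^{-\nu_r}\kappa^{-(\nu_r,\,\mu_{<r}-\mu_{>r})/2}\,(\Gamma_pV_p)\big|_{a_r\mapsto qa_r}.$$
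The monomial on the right is the weight of $\mathscr D_{r-1}\mathscr D_r^{-1}$. Now apply Theorem 1.2. ∎

The equations in $a$ for $\mathcal M$ are the quantum Knizhnik–Zamolodchikov equations [Ok]. So these equations govern the dependence of $V^!$ on its Kähler parameters. This is a K-theoretic counterpart of the theorem of [Da].

### 7.3. Cotangent bundles

For $(\lambda_1,\lambda_2)=(\omega,\omega^*)$ and $\mu=0$, the Coulomb branch is $T^*(G/P)$, where $G/P=\mathrm{Gr}^\omega$. In types $E_6$ and $E_7$, Theorem 1.2 thus computes vertex functions of the cotangent bundles of the Cayley plane and the Freudenthal variety. For quadrics, both sides are quasimap counts.

**Example 7.3.** Take type $D_n$ with $\lambda_1=\lambda_2=\omega_1$ and $\mathsf v=(2,\dots,2,1,1)$. Then $\mathcal M^!$ is the cotangent bundle of the quadric in $\mathbb P^{2n-1}$. It is also the symplectic quotient of
$$\operatorname{Hom}(\mathbb C^{2n},\mathbb C^2)\oplus T^*\operatorname{Hom}(\mathbb C^2,\mathbb C)$$
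by $SL_2\times\mathbb C^\times$, where $\mathbb C^{2n}$ carries its quadratic form.

To see this, note that a point is semistable exactly when the composite $m_1:\mathbb C^{2n}\to\mathbb C$ is nonzero. Fixing the map $\mathbb C^2\to\mathbb C$ reduces the group to a Borel subgroup, which acts freely. The moment map equations leave an isotropic vector $m_1$ and a vector $m_2\in m_1^\perp/m_1$, scaled with opposite weights. This is the cotangent bundle of the quadric.

An isotropic splitting of $\mathbb C^{2n}$ gives a polarization. Let $\varepsilon_j$ be the standard weights. The nonzero $\mathsf A$-weights that occur are $\pm\varepsilon_j\pm\varepsilon_k$ and $\pm2\varepsilon_j$, and they are primitive in the root lattice. So Theorem 2.4 applies.

Let $p=(\varepsilon_1,-\varepsilon_1)$ and $\zeta_j=z^{\varepsilon_j}$. Fixed quasimaps to $\mathcal M^!$ based at $p$ are indexed by degrees $0\le d\le e$ for $SL_2$ and $\mathbb C^\times$. By (2.3), their count is
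$$\sum_{0\le d\le e}u^e\,\{1\}^!_d\{1\}^!_{e-d}\,\frac{\{\zeta_1^2\}^!_d\,\{\kappa\zeta_1^2\}^!_{e+d}}{\{\zeta_1^2\}^!_{2d}\,\{\kappa\zeta_1^2\}^!_{2d}}\prod_{j=2}^n\{\zeta_1/\zeta_j\}^!_d\,\{\zeta_1\zeta_j\}^!_d .$$
At $z=0$ this series is $\Gamma(u)\Gamma(\hbar^{n-2}u)=\Gamma_p$. So the scalar in Theorem 2.3 is $1$, by Corollary 7.1, and the series equals
$$\frac{\Gamma(u)\,\Gamma(\hbar^{n-2}u)}{\prod_{j=2}^n\Gamma^!(\zeta_1/\zeta_j)\,\Gamma^!(\zeta_1\zeta_j)}\ V_p .$$
Here $V_p$ is the quasimap count (3.2) of the type D quiver variety.
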